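\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{THEOREM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\def\para{\refstepcounter{thm}\par\medskip\noindent\textbf{\thethm .} }

\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\rad{\operatorname{rad}}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cM{\mathcal M}
\newcommand\fm{\mathfrak m}
\newcommand\la{\lambda}
\newcommand\ol{\overline}
\newcommand\gen[1]{\langle #1\rangle}
\newcommand\kst{k\langle s,t\rangle}
\newcommand\Kst{K\langle s,t\rangle}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\title[Tame and wild Artin algebras]{Tame and wild Artin algebras with algebraically closed residue field}
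\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the tame--wild dichotomy for Artin algebras which need not contain a field, assuming that the residue field of the base ring is algebraically closed. In the tame case, every module of finite length is glued along a tree from submodules whose lengths are bounded in terms of the length of the algebra.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Among the blocks of Hecke algebras, and among cellular algebras in general, the tame ones are those whose modules one hopes to describe. Ariki, Kase, Miyamoto and Wada \cite{AKMW} classified the self-injective cellular algebras of polynomial growth over an algebraically closed field of characteristic different from two. They start from existing lists of algebras, and they stop at polynomial growth for lack of a method which applies to an arbitrary tame algebra.

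Two questions lie behind this restriction. The first is what tameness by itself says about the shape of a module. The definition treats one dimension at a time, and it does not tell how large modules are made from small ones.

The second concerns the base field. Hecke algebras are defined over rings, and their reductions modulo $p^n$, for $n\ge2$, are self-injective cellular algebras which contain no field. A small example of such an algebra is $W_2(K)[Y]/(Y^2)$, where $W_2(K)$ is the ring of Witt vectors of length two. It is the analogue of the algebra $K[X,Y]/(X^2,Y^2)$ in the list of \cite{AKMW}. Drozd's tame--wild theorem \cite{D,CB1} does not apply to these algebras. Crawley-Boevey \cite{CB2,CB3} proposed a form of the dichotomy which makes sense for every Artin algebra: either there are only finitely many generic modules of each endolength, or some generic module has an endomorphism ring which satisfies no polynomial identity, and not both. Here the \emph{endolength} of a module is its length over its endomorphism ring, and a \emph{generic} module is an indecomposable module of infinite length and finite endolength. This conjecture holds for algebras over an algebraically closed field \cite{CB2}, and there are partial results over perfect fields \cite{BPS}.

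We answer both questions by one method. Let $k$ be a commutative artinian local ring with maximal ideal $\fm$ and algebraically closed residue field $K$. Fix a lift $\tilde\la\in k$ of each $\la\in K$, and let $k(x)$ be the localization of $k[x]$ at $\fm[x]$. Let $A$ be an Artin $k$-algebra. A \emph{family} is an $A$-$k[x]$-bimodule $\cB$, finitely generated over $k[x]$, such that
\begin{itemize}
\item the modules $\cB(\la)=\cB/\cB(x-\tilde\la)$ are indecomposable and pairwise non-isomorphic for almost all $\la\in K$,
\item the ring $\End_A(\cB\otimes_{k[x]}k(x))$ is local with residue field $K(x)$.
\end{itemize}
Its \emph{members} are the modules $\cB/\cB(x-\tilde\la)^m$ and the generic module $\cB\otimes_{k[x]}k(x)$.

A \emph{tree decomposition} of a module $M$ of finite length is a collection of submodules $M_\sigma$ with sum $M$, indexed by the nodes of a finite tree, with the following property. For each edge $\{\sigma,\tau\}$, the sum of the submodules on the side of $\sigma$ meets the sum of those on the side of $\tau$ in $M_\sigma\cap M_\tau$. We call the $M_\sigma$ \emph{bags}, and their largest length is the \emph{width}. Thus $M$ is obtained by amalgamating the bags along the edges, and we have an exact sequence
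\[
0\to\bigoplus_{\{\sigma,\tau\}}M_\sigma\cap M_\tau\to\bigoplus_\sigma M_\sigma\to M\to0 .
\]

We may assume that $A$ is basic. In the following theorem, (1) is Theorem \ref{T families}, (2) is Theorem \ref{T width}, and (3) and (4) are Lemma \ref{L wild}.

\begin{THEOREM}\label{Main}
Let $A$ be a basic Artin $k$-algebra of length $\ell$. Then exactly one of the following two cases occurs.

\smallskip\noindent
{\bf The tame case.}
\begin{itemize}
\item[(1)] For each $d$, all but finitely many indecomposable modules of endolength at most $d$ are members of finitely many families. In particular, there are only finitely many generic modules of each endolength. Every generic module $G$ satisfies $\End_A(G)/\rad\End_A(G)\cong K(x)$.
\item[(2)] Every module of finite length has a tree decomposition of width at most $12\ell^3$.
\end{itemize}
{\bf The wild case.}
\begin{itemize}
\item[(3)] There is an $A$-$\kst$-bimodule $\cM$, finitely generated over $\kst$, with the following property. Let $V$ and $V'$ be nilpotent $\kst$-modules which are free of finite rank over $k$. If $\cM\otimes_{\kst}V\cong\cM\otimes_{\kst}V'$, then $V/\fm V\cong V'/\fm V'$ as $\Kst$-modules.
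\item[(4)] There are infinitely many generic modules of the same endolength, and there is a generic module whose endomorphism ring satisfies no polynomial identity.
\end{itemize}
\end{THEOREM}

The radical of $\End_A(G)$ is nilpotent, so Theorem \ref{Main} proves Crawley-Boevey's conjecture for Artin algebras whose center has algebraically closed residue fields. We do not settle it for other residue fields. For $k=K$, the alternative between (1) and (3), (4) is due to Drozd and Crawley-Boevey, with a stronger form of (3). Our proof uses neither their dichotomy nor bocses. We know of no earlier general dichotomy in mixed characteristic, and we have not found (2) in the literature even for $k=K$.

The closest earlier work is the treatment of Drozd's theorem by Gabriel, Nazarova, Roiter, Sergeichuk and Vossieck \cite{GNRSV}. The induction on a minimal ideal, the subspaces which avoid finitely many subfunctors, and the pencils go back to that paper. We add three ingredients. We filter one module of finite endolength at a time. We use ultraproducts to obtain finiteness, so that no family has to be carried through a reduction algorithm. Finally, we bound the part of a module to which later layers can be attached.

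Tree decompositions are borrowed from graph theory \cite{RS}. Earlier results in the direction of (2) are Ringel's theorem on tree modules \cite{R2}, and the hyperfiniteness theorems of Elek \cite{El} and Eckert \cite{Ec1,Ec2} for string algebras, tame quivers and clannish algebras. Chen, Chen, Wen and Xia \cite{CCWX} recently proved that tame algebras over a field have representation dimension at most three. Their theorem controls the terms of a two-term resolution of each module, whereas (2) also prescribes the shape of the map.

\medskip
{\bf Notation :}
Modules are left modules and may have infinite length. The ring $k$ acts centrally on all bimodules, and an unadorned tensor product is taken over $k$. For a free $k$-module $V$, we put $\ol V=V/\fm V$. The radical of $A$ is $J$. If $\varphi$ is a homomorphism of modules and $\Phi$ is a functor, we write $\varphi u$ for $\Phi(\varphi)(u)$. \emph{Almost all} means all but finitely many. When an ultrafilter is fixed, \emph{most} refers to the ultrafilter.

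%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Endofinite modules and wild algebras}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section collects the standard facts we need, for which we refer to \cite{CB3}, \cite{CB4} and \cite{P}, and fixes our definition of wildness.

\para{\bf Coherent functors.}
A $k$-linear functor $\Phi$ from $A$-modules to $k$-modules is \emph{coherent} if it commutes with products and filtered colimits. Equivalently, it is the cokernel of a morphism $\Hom_A(Y',-)\to\Hom_A(Y,-)$ with $Y$ and $Y'$ of finite length. Coherent functors form an abelian category, and they are determined by their restrictions to modules of finite length. They commute with direct sums and ultraproducts. Thus $\Phi(X\otimes V)=\Phi(X)\otimes V$ for a free $k$-module $V$, and $\Phi$ vanishes on an ultraproduct if and only if it vanishes on most factors. If $r$ is a coherent subfunctor of the identity, then $L\mapsto\Phi(rL)$ and $L\mapsto\Phi(L/rL)$ are coherent.

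Let $W$ be indecomposable of finite length. Then $\End_A(W)$ has residue field $K$, so the endolength of $W$ is its length over $k$. Let $\rad(W,X)$ be the set of maps $W\to X$ which are not split monomorphisms. These are the maps which factor through the left almost split map starting at $W$. Hence
\[
m_W=\Hom_A(W,-)/\rad(W,-)
\]
is a simple coherent functor. It satisfies $m_W(W\otimes V)=\ol V$, and it vanishes on modules without a summand $W$. We extend $\rad(-,X)$ additively to all modules of finite length. By the Harada--Sai lemma, a composite of $2^n$ radical maps between indecomposable modules of length at most $n$ is zero.

A module $L$ is \emph{endofinite} if its endolength is finite. In that case $\Phi(L)$ has finite length over $\End_A(L)$ for every coherent functor $\Phi$.

\begin{prop}[{\cite{CB3}, \cite{P}, \cite{R1}}]\label{P endo}\
\begin{enumerate}
\item An endofinite module is a direct sum of copies of finitely many indecomposable endofinite modules. These have local endomorphism rings with nilpotent radical.
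\item The class of modules of endolength at most $d$ is closed under direct summands and ultraproducts.
\item The only generic representation of the Kronecker quiver over $K$ is the pair of maps $1,x:K(x)\to K(x)$.
\end{enumerate}
\end{prop}

\para{\bf Five subspaces.}
For a $\Kst$-module $E$, define $\iota_1,\dots,\iota_5:E\to E^2$ by sending $u$ to
\[
(u,0),\quad(0,u),\quad(u,u),\quad(u,su),\quad(u,tu).
\]
Define $\pi_1,\dots,\pi_5:E^2\to E$ by sending $(u,u')$ to
\[
u',\quad u,\quad u'-u,\quad u'-su,\quad u'-tu.
\]
Let $\Theta(E)$ be the space $E^2$ with the five subspaces $\operatorname{Im}\iota_a=\operatorname{Ker}\pi_a$. The functor $\Theta$ is fully faithful.

We call a $\kst$-module $V$ \emph{regular} if it is free over $k$ and $1+\alpha\otimes s+\beta\otimes t$ is injective on $K^n\otimes\ol V$ for all $n$ and all $\alpha,\beta\in M_n(K)$.

\begin{definition}
The algebra $A$ is \emph{wild} if there exist an $A$-$\kst$-bimodule $\cM$, finitely generated over $\kst$, and a coherent functor $\Psi$ to $K$-spaces with five coherent subfunctors, such that
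\[
\Psi(\cM\otimes_{\kst}V)\cong\Theta(\ol V)
\]
as spaces with five subspaces, for every regular module $V$.
\end{definition}

If a factor algebra $A/I$ is wild, then so is $A$, because we may compose $\Psi$ with $L\mapsto L/IL$.

\begin{lem}\label{L wild}
If $A$ is wild, then (3) and (4) of Theorem \ref{Main} hold.
\end{lem}

\begin{proof}
Nilpotent modules which are free over $k$ are regular. This gives (3).

For $\la\in K$, let $s$ and $t$ act on $V_\la=k(x)$ as $x$ and $\tilde\la x$. Then $V_\la$ is regular. The modules $\cM\otimes_{\kst}V_\la$ have bounded length over $k(x)$, hence bounded endolength. As $\ol V_\la$ is indecomposable, some indecomposable summand $G_\la$ has $\Psi(G_\la)\cong\Theta(\ol V_\la)$. The $G_\la$ are therefore generic and pairwise non-isomorphic, and infinitely many of them have the same endolength.

Order the free group on $s,t$ so that $s,t>1$, and let $\Gamma$ be its Malcev--Neumann series ring over $k$ (see \cite[\S14]{L}). It is a directed union of products of copies of $k$, so it is flat and hence free over $k$. The ring $\ol\Gamma$ is a division ring, and comparing lowest terms shows that $\Gamma$ is regular. The module $\cM\otimes_{\kst}\Gamma$ has finite length over $\Gamma$, so it is endofinite. Choose an indecomposable summand $G$ with $\Psi(G)\neq0$. Then $\Psi(G)\cong\Theta(E)$ for a nonzero $\Kst$-submodule $E$ of $\ol\Gamma$, and $E$ is faithful.

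The local ring $R=\End_A(G)$ acts on $E$, commuting with $s$ and $t$, and $E$ has finite length over $R$. Suppose that $R$ satisfies a polynomial identity. Then so do the matrix rings over $R/\rad R$, and the action on the radical layers of $E$ shows that $\End_R(E)$ does too. This is impossible, since $\End_R(E)$ contains $\Kst$. Hence $R$ satisfies no polynomial identity, and in particular $G$ has infinite length.
\end{proof}

\para{\bf Strategy.}
Since (1) and (4) exclude each other, it remains to prove (1) and (2) when $A$ is not wild. Both are clear if $J=0$, and we argue by induction on $\ell$.
\begin{description}
\item[Strategy 1] We filter a module by functorial submodules, starting from its largest submodule over a proper factor algebra (\S3).
\item[Strategy 2] We show that a minimal layer of the filtration has a normal form, since otherwise five arbitrary subspaces can be recovered from a module (\S4).
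\item[Strategy 3] We prove that a generic summand, once it appears, is not touched by later layers. Applying this to an ultraproduct gives (1) (\S5).
\item[Strategy 4] We attach all later layers to a given summand through only six cocycles. This gives (2) (\S6).
\end{description}
From now on, $A$ is basic. In \S3 and \S4 we assume $J\ne0$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Functorial filtrations}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we define the filtrations and determine which extensions can be recovered from them.

\para
Choose primitive idempotents $e,e'$ and $0\neq\rho\in e'Je$ with $J\rho=\rho J=0$. Then $I=k\rho$ is an ideal of length one. Put
\[
\Omega=Je,\qquad S=Ae/\Omega,\qquad F=\Ext^1_A(S,-).
\]
The functor $F$ is coherent and takes values in $K$-spaces. Elements of $F(X)$ are represented by maps $\Omega\to X$, which we call \emph{cocycles}. For $v\in F(Y)$, let $\gen v$ be the subfunctor $X\mapsto\Hom_A(Y,X)v$ of $F$. It is coherent if $Y$ has finite length.

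A $K$-linear map $\partial:U\to F(X)$ defines an extension
\[
0\to X\to X[\partial]\to S\otimes U\to0 .
\]
Conversely, if $L/X$ is a direct sum of copies of $S$, then $L\cong X[\partial]$ for the connecting map $\partial:\Hom_A(S,L/X)\to F(X)$.

Let $r_0L=\{z\in L\mid\rho z=0\}$. This is an $A/I$-module. The quotient $L/r_0L$ is killed by $J$ and by $1-e$, so it is a direct sum of copies of $S$. Since $\rho\Omega=0$, every cocycle $\Omega\to L$ has its image in $r_0L$. Let $P_{-1}(X)\subset F(X)$ consist of the classes of the cocycles $c$ with $c(\rho)\in\rho X$. This defines a coherent subfunctor of $F$.

\begin{definition}
A \emph{stage} consists of subfunctors $P_0,\dots,P_{i-1}$ of $F$ and subfunctors $r_0\subset\dots\subset r_i$ of the identity, such that the following hold for $0\le j<i$.
\begin{description}
\item[(S1)] $P_j=\gen{v_j}$, where $v_j\in F(Y_j)$ and $Y_j$ is a module of finite length with $r_jY_j=Y_j$.
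\item[(S2)] $r_{j+1}L/r_jL=S\otimes U_j(L)$, where
\[
U_j(L)=\{u\in\Hom_A(S,L/r_jL)\mid\partial u\in P_j(r_jL)\}.
\]
\end{description}
A map $\partial:U\to F(X)$ is \emph{admissible} at this stage if $\partial^{-1}P_j(X)=0$ for $-1\le j<i$. An element of $F(X)$ is \emph{admissible} if it lies in none of these $P_j(X)$.
\end{definition}

By induction, the functors $r_j$ and $U_j$ are coherent.

\begin{lem}\label{L adm}
Let $L=X[\partial]$. Then $r_iL\subset X$ if and only if $\partial$ is admissible, and in that case $r_iL=r_iX$. In particular, $r_ir_iM=r_iM$ for every module $M$.
\end{lem}

\begin{proof}
Let $i=0$. If $z\in eL$ lifts $u\in U$, then $\partial u$ is represented by $\omega\mapsto\omega z$. Thus $\partial u\in P_{-1}(X)$ if and only if $z+X$ meets $r_0L$. As $r_0L\cap X=r_0X$, the assertion follows.

We pass from $i$ to $i+1$. Both conditions for $i+1$ imply the conditions for $i$, so we may assume $r_iL=r_iX$. Call this module $Y$. Put $U_L=\Hom_A(S,L/Y)$ and $U_X=\Hom_A(S,X/Y)$, so that $U=U_L/U_X$. Let $\partial_L:U_L\to F(Y)$ be the connecting map.

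The natural map $F(Y)\to F(X)$ has kernel $\partial_LU_X$. It maps $P_i(Y)$ onto $P_i(X)$, because every map $Y_i\to X$ has its image in $r_iX=Y$. Hence $u\in U_L$ is sent into $P_i(X)$ if and only if $u\in U_i(L)+U_X$. Therefore $\partial^{-1}P_i(X)=0$ if and only if $U_i(L)\subset U_X$, that is, $r_{i+1}L\subset X$. In that case $U_i(L)=U_i(X)$, so $r_{i+1}L=r_{i+1}X$.
\end{proof}

We write $\cC_i$ for the category of modules $X$ of finite length with $r_iX=X$. It is closed under finite direct sums and direct summands.

\begin{lem}\label{L bimod}
Let $X\in\cC_i$, and let $\partial_0,\partial_1,\partial_2:K^n\to F(X)$ be linear maps with $\partial_0$ admissible. There is an $A$-$\kst$-bimodule $\cM$, finitely generated over $\kst$, such that for every regular $V$ the module $L=\cM\otimes_{\kst}V$ has $r_iL=X\otimes V$ and connecting map
\[
\partial_V=\partial_0\otimes1+\partial_1\otimes s+\partial_2\otimes t:\ \ol V^{\,n}\to F(X)\otimes\ol V .
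\]
\end{lem}

\begin{proof}
Represent $\partial_0,\partial_1,\partial_2$ by maps $c_0,c_1,c_2:\Omega^n\to X$. Let $\cM$ be the pushout of $\Omega^n\otimes\kst\subset(Ae)^n\otimes\kst$ along $c_0\otimes1+c_1\otimes s+c_2\otimes t$. Since $V$ is free over $k$, we have $L=(X\otimes V)[\partial_V]$. For $-1\le j<i$, choose a left inverse of $K^n\to F(X)/P_j(X)$. Its composite with $\partial_V$ has the form $1+\alpha\otimes s+\beta\otimes t$, so it is injective. Thus $\partial_V$ is admissible, and Lemma \ref{L adm} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The normal form of a layer}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, $A$ is not wild and a stage is fixed. The main result is Proposition \ref{P normal}. We begin with two configurations which cannot occur. The indices $a,b$ run from $1$ to $5$.

\begin{lem}\label{L test1}
Let $Y\in\cC_i$, and let $v\in F(Y)$ be admissible. There are no elements $w_a\in F(W_a)$, with $W_a\in\cC_i$, such that each $w_a$ lies outside the subfunctor $N_a=\gen v+\sum_{b\ne a}\gen{w_b}$.
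\end{lem}

\begin{proof}
Otherwise, apply Lemma \ref{L bimod} to $X=Y^2\oplus\bigoplus_aW_a$ and
\[
\partial_V(u)=\bigl(v\otimes u,\ (w_a\otimes\pi_a(u))_a\bigr)\qquad(u\in\ol V^{\,2}).
\]
The first component makes $\partial_0$ admissible. Let $\Psi(L)=\Hom_A(S,L/r_iL)$, with the subspaces $\partial^{-1}N_a(r_iL)$. The element $\partial_V(u)$ lies in $N_a$ if and only if $\pi_a(u)=0$. Hence $A$ is wild, a contradiction.
\end{proof}

\begin{lem}\label{L test2}
Let $W,Y_a\in\cC_i$ with $W$ indecomposable. Let $v_a\in F(Y_a)$ be admissible, and let $w_a\in F(W)$. Let $N_a\subset F$ be coherent subfunctors such that
\[
\gen{v_a}+\rad(W,-)w_a\subset N_a,\qquad w_a\notin N_a(W),
\]
and put $N_a^+=N_a+\gen{w_a}$. Then neither of the following holds.
\begin{itemize}
\item[(a)] $v_b\notin N_a^+(Y_b)$ whenever $b\ne a$.
\item[(b)] For each $a$, the functor $N_a$ contains every $v_b$ and the $w_b$ with $b<a$, and the $w_b$ with $b>a$ are linearly independent modulo $N_a^+(W)$.
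\end{itemize}
\end{lem}

\begin{proof}
Apply Lemma \ref{L bimod} to $X=\bigoplus_aY_a\oplus W^2$ and
\[
\partial_V(u_1,\dots,u_5)=\Bigl((v_a\otimes u_a)_a,\ \sum_aw_a\otimes\iota_a(u_a)\Bigr).
\]
The first five components make $\partial_0$ admissible. Evaluation at $w_a$ gives an isomorphism $m_W\cong N_a^+/N_a$. For a module $L$, let $\Psi_a(L)$ be the image of $\operatorname{Im}\partial\cap N_a^+(r_iL)$ in $m_W(r_iL)$, and put $\Psi=\sum_a\Psi_a$.

In case (a), $\partial_V(u)$ lies in $N_a^+$ if and only if $u_b=0$ for all $b\ne a$. In case (b), it does so if and only if $u_b=0$ for all $b>a$. In both cases its image is then $\iota_a(u_a)\in m_W(W^2\otimes V)=\ol V^{\,2}$. Hence $A$ is wild, a contradiction.
\end{proof}

\begin{prop}\label{P four}
Let $Y\in\cC_i$, let $v\in F(Y)$ be admissible, and put $Q=F/\gen v$.
\begin{enumerate}
\item There are at most $4\cdot2^n$ isomorphism classes of indecomposable $W\in\cC_i$ of length at most $n$ with $Q(W)\ne0$.
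\item $\dim Q(W)\le4$ for every indecomposable $W\in\cC_i$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $X$ be a finite direct sum of pairwise non-isomorphic such modules. By the Harada--Sai lemma, the $\End_A(X)$-module $Q(X)$ has at most $2^n$ radical layers. Suppose that a layer has dimension at least five. Choose five independent elements of it, each belonging to one summand of $X$. Their lifts contradict Lemma \ref{L test1}. Hence $\dim Q(X)\le4\cdot2^n$.

(ii) Otherwise there are $w_1,\dots,w_5\in F(W)$ such that $w_1,\dots,w_a$ span an $a$-dimensional $\End_A(W)$-submodule of $Q(W)$, for each $a$. Put $v_a=v$ and
\[
N_a=\gen v+\sum_{b<a}\gen{w_b}+\rad(W,-)w_a .
\]
Then condition (b) of Lemma \ref{L test2} holds, a contradiction.
\end{proof}

\para{\bf Stars and pencils.}\label{setup}
Fix $Y\in\cC_i$ and an admissible $v\in F(Y)$. Put $P=\gen v$ and $P'=\rad(Y,-)v$. The functor $P/P'$ is semisimple, so
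\[
P/P'\cong\bigoplus_{h=1}^nm_{W_h}\otimes T_h,\qquad T_h=P(W_h)/P'(W_h)\ne0,
\]
where the $W_h$ are pairwise non-isomorphic indecomposable summands of $Y$. We call the class $\bar u$ of $u\in P(X)$ in $P(X)/P'(X)$ its \emph{top}. Put $X_P=\bigoplus_hW_h$.

By Nakayama's lemma for the $\End_A(Y)$-module $P(Y)$, any elements whose tops span all the $T_h$ generate $P$. In particular $P(X_P)\not\subset P_j(X_P)$ for $-1\le j<i$. As $K$ is infinite, we may fix an admissible element $y=(y_h)\in P(X_P)$ with $\bar y_h\ne0$ for all $h$.

\begin{prop}\label{P pencil}
After renumbering the $W_h$, one of the following holds.
\begin{description}
\item[Star] All $T_h$ have dimension one, and $P'=\rad(X_P,-)y$.
\item[Pencil] $\dim T_1=2$, and the other $T_h$ have dimension one. Fix $y'\in P(W_1)$ such that $\bar y_1,\bar y'$ is a basis of $T_1$. Then there is a finite set $\Sigma\subset K$ such that, for $\la\notin\Sigma$, the element $y+\la y'$ is admissible and
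\[
P'(X)=\rad(X_P,X)(y+\la y')\quad\text{whenever }r_iX=X .
\]
\end{description}
\end{prop}

\begin{proof}
Suppose that $\sum_h(\dim T_h-1)\ge2$. Choose $y'\in P(W_g)$ and $y''\in P(W_h)$, where $g=h$ is allowed, such that $\bar y_1,\dots,\bar y_n,\bar y',\bar y''$ are linearly independent. Extend them to bases of $T_1,\dots,T_n$. The coefficients of $\bar y_g$ and $\bar y'$ are morphisms $\gamma_g,\gamma':P\to m_{W_g}$, and those of $\bar y_h$ and $\bar y''$ are morphisms $\gamma_h,\gamma'':P\to m_{W_h}$. Apply Lemma \ref{L bimod} to $X_P$ and
\[
\partial_V(u)=y\otimes u+y'\otimes su+y''\otimes tu .
\]
Let $\Psi(L)$ be the space of pairs $(u,u')$ of elements of $\operatorname{Im}\partial\cap P(r_iL)$. Take the subspaces defined by
\[
u'=0,\quad u=0,\quad u'=u,\quad\gamma_g(u')=\gamma'(u),\quad\gamma_h(u')=\gamma''(u).
\]
For $L=\cM\otimes_{\kst}V$ this is $\Theta(\ol V)$, so $A$ is wild, a contradiction. Thus the dimensions are as stated.

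Let $z\in P(X_P)$ have all $\bar z_h\neq0$, and let $\varphi:X_P\to X$. Then $\varphi z\in P'(X)$ if and only if $\varphi\in\rad(X_P,X)$. So $P'(X)=\rad(X_P,X)z$ as soon as $P'(X)\subset\gen z(X)$. In the star case $y$ generates $P$, and we are done.

Consider the pencil case. Since $y$ is admissible, so is $y+\la y'$ for almost all $\la$. The functor $X\mapsto P'(r_iX)$ is coherent, hence a quotient of $\Hom_A(Z_0,-)$ for some $Z_0$ of finite length. Putting $Z=r_iZ_0\in\cC_i$, we obtain $\zeta\in P'(Z)$ with
\begin{equation}\label{E gen}
P'(X)=\Hom_A(Z,X)\zeta\quad\text{whenever }r_iX=X .
\end{equation}
It suffices to show that $P'(Z)\subset\gen{y+\la y'}(Z)$ for almost all $\la$.

If not, there are an indecomposable summand $W$ of $Z$ and five distinct $\la_a$ such that $v_a=y+\la_ay'$ is admissible and $P'(W)\not\subset\gen{v_a}(W)$. Choose $w_a\in P'(W)$ which spans a simple $\End_A(W)$-module modulo $\gen{v_a}(W)$. Put $N_a=\gen{v_a}+\rad(W,-)w_a$. Then $w_a\notin N_a(W)$ and $N_a^+\subset\gen{v_a}+P'$. The image of $N_a^+(W_1)$ in $T_1$ is therefore the line through $\bar y_1+\la_a\bar y'$. So condition (a) of Lemma \ref{L test2} holds, a contradiction.
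\end{proof}

\para{\bf Standard modules.}
In the pencil case, let $\Lambda\subset\Lambda^+$ be one of the following pairs of free $k$-modules.
\begin{itemize}
\item The polynomials of degree $<m$ and of degree $\le m$ in $k[x]$, for $m\ge1$.
\item $\Lambda=\Lambda^+=k[x]/(x-\tilde\la)^m$, for $\la\notin\Sigma$ and $m\ge1$.
\item $\Lambda=\Lambda^+=k(x)$.
\end{itemize}
Put $X_\Lambda=W_1\otimes\Lambda^+\oplus\bigoplus_{h>1}W_h\otimes\Lambda$, and define
\[
\partial_\Lambda:\ol\Lambda\to P(X_\Lambda),\qquad u\mapsto y\otimes u+y'\otimes xu .
\]
We call the modules $X_\Lambda[\partial_\Lambda]$ \emph{standard}, and those of the first kind \emph{strings}. The others are the modules $\cB\otimes_{k[x]}\Lambda$. Here $\cB$ is the pushout of $\Omega[x]\subset Ae[x]$ along $c+c'x$, where $c$ and $c'$ represent $y$ and $y'$.

In the star case there is one standard module, the \emph{star}. It is given by $\Lambda=k$, $X_\Lambda=X_P$ and $\partial_\Lambda(1)=y$.

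Let $\gamma_h:P\to m_{W_h}$ be the coefficient of $\bar y_h$. In the pencil case, let $\gamma':P\to m_{W_1}$ be the coefficient of $\bar y'$, and let $K[x]_\Sigma$ be obtained from $K[x]$ by inverting $x-\la$ for $\la\in\Sigma$.

\begin{lem}\label{L standard}
The maps $\partial_\Lambda$ are admissible, the standard modules are indecomposable, and $\cB$ is a family.
\end{lem}

\begin{proof}
We treat the pencil case. The star case is the same, with the Kronecker representation below replaced by the space $K$.

Modulo $P_j$, the vector $y+xy'$ does not vanish outside $\Sigma$. So it defines a split monomorphism over $K[x]_\Sigma$, and $\partial_\Lambda$ is admissible for the last two kinds of $\Lambda$. For a string, $\partial_\Lambda$ is a restriction of $\partial_{k(x)}$.

Let $L=X_\Lambda[\partial_\Lambda]$. Then $r_iL=X_\Lambda$ by Lemma \ref{L adm}. Hence the Kronecker representation
\[
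(\gamma_1\partial_\Lambda,\gamma'\partial_\Lambda)=(1,x):\ \ol\Lambda\to\ol{\Lambda^+}
\]
is functorially attached to $L$. Its endomorphism ring is local. An endomorphism of $L$ which acts on it as zero maps $L$ into $X_\Lambda$. It also acts as zero on every $m_{W_h}(X_\Lambda)$, since $\gamma_h\partial_\Lambda$ is bijective for $h>1$. So it is nilpotent by the Harada--Sai lemma. Therefore $L$ is indecomposable.

The Kronecker representation distinguishes the modules $\cB(\la)$ with $\la\notin\Sigma$. For $\Lambda=k(x)$, we have obtained a surjection $\End_A(L)\to K(x)$ with nil kernel.
\end{proof}

\begin{prop}\label{P normal}
Let $X$ be an endofinite module with $r_iX=X$, and let $\partial:U\to P(X)$ be a linear map such that every $\gamma_h\partial$ is injective. In the pencil case, assume also that $(\gamma'-\la\gamma_1)\partial$ is injective for $\la\in\Sigma$, and that the Kronecker representation $(\gamma_1\partial,\gamma'\partial)$ is endofinite.
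\begin{enumerate}
\item $X[\partial]$ is a direct sum of standard modules and a direct summand of $X$.
\item Every map $U\to P(X)$ with the same top as $\partial$ is obtained from $\partial$ by an automorphism of $X$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $X=X'\oplus\bigoplus_hW_h\otimes V_h$, where $V_h$ is free over $k$ and $X'$ has no summand $W_h$. Then $m_{W_h}(X)=\ol V_h$, and every basis of $\ol V_h$ lifts to a basis of $V_h$.

In the star case, decompose $U$ into lines. In the pencil case, use Proposition \ref{P endo} and Kronecker's classification. By the injectivity assumptions, $(\gamma_1\partial,\gamma'\partial)$ is a direct sum of representations $(1,x):\ol\Lambda\to\ol{\Lambda^+}$ as above and copies of $0\to K$. In both cases, identify $U$ with a subspace of each remaining $\ol V_h$ by $\gamma_h\partial$, and choose a complement. Lifting bases, we obtain
\[
X=X''\oplus\bigoplus X_\Lambda,\qquad U=\bigoplus\ol\Lambda,
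\]
such that $\partial^\circ=\bigoplus\partial_\Lambda$ has the same top as $\partial$. The map $\partial^\circ$ was constructed from the top alone. So both assertions follow if we find an automorphism of $X$ which takes $\partial^\circ$ to $\partial$.

Put $\psi=\partial-\partial^\circ:U\to P'(X)$. We claim that, for each summand $\ol\Lambda$, there is a map $\varphi:X_\Lambda\to X$ which is radical on every copy of every $W_h$ and satisfies $\varphi\partial_\Lambda=\psi|_{\ol\Lambda}$. Extend these maps by zero on $X''$ to an endomorphism $\varphi$ of $X$. It is nilpotent by the Harada--Sai lemma, so $1+\varphi$ is the required automorphism.

In the star case, the claim is the equality $P'=\rad(X_P,-)y$. In the pencil case, it suffices to treat the last two kinds of $\Lambda$. Indeed, for a string we may extend $\psi$ linearly to $K(x)$, solve the problem there, and restrict the solution. So $\ol\Lambda$ is a $K[x]_\Sigma$-module.

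By \eqref{E gen}, there are a free $k$-module $V$ and a map $g:Z\otimes V\to X$ such that $\psi|_{\ol\Lambda}=g\psi_0$ for some $\psi_0:\ol\Lambda\to P'(Z)\otimes\ol V$. Put $R=\rad(X_P,Z)\otimes K$, and let $\epsilon,\epsilon':R\to P'(Z)$ be the evaluations at $y$ and $y'$. These are maps of finite dimensional spaces, and $\epsilon+\la\epsilon'$ is onto for $\la\notin\Sigma$. Hence $\epsilon+x\epsilon'$ is onto over $K[x]_\Sigma$. Tensoring it with the $K[x]_\Sigma$-module $\Hom_K(\ol\Lambda,\ol V)$, we find a linear map $f:\ol\Lambda\to R\otimes\ol V$ with
\[
\epsilon f(u)+\epsilon'f(xu)=\psi_0(u)\qquad(u\in\ol\Lambda).
\]
Lift $f$ to a $k$-linear map $\Lambda\to\rad(X_P,Z)\otimes V$, and regard it as a map $X_P\otimes\Lambda\to Z\otimes V$. Its composite with $g$ proves the claim.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Modules of bounded endolength}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

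The aim of this section is to prove (1) of Theorem \ref{Main}. We continue to assume that $A$ is not wild. First we show that generic summands play no part in later layers.

\begin{lem}\label{L generic}
Fix a stage. Let $X=Y\oplus H$ satisfy $r_iX=X$, where $Y$ has finite length and $H$ is a finite direct sum of generic members of families. If $u=(v,w)\in F(X)$ is admissible, then $\gen u=\gen v$.
\end{lem}

\begin{proof}
Write $H=\cB\otimes_{k[x]}k(x)$, where $\cB$ is a finite direct sum of families. After multiplying $w$ by a unit of $k(x)$, we may assume that it comes from $F(\cB)$. It then has specializations $w_\la\in F(\cB(\la))$. Put $u_\la=(v,w_\la)$.

Fix a non-principal ultrafilter on $K$, and let $k^*$ be the ultrapower of $k$. The element $(\tilde\la)_\la$ defines a homomorphism $k(x)\to k^*$. Both rings are free over $k$. Lifting a $K(x)$-basis of $k^*/\fm k^*$, we see that $k^*$ has a $k(x)$-basis containing $1$. The ultraproduct of the $\cB(\la)$ is $\cB\otimes_{k[x]}k^*$, which is thus a direct sum of copies of $H$. Moreover, $X$ is a direct summand of the ultraproduct of the $Y\oplus\cB(\la)$, and the inclusion sends $u$ to $(u_\la)_\la$. Hence, for most $\la$, we have $\cB(\la)\in\cC_i$ and $u_\la$ is admissible. Let $D$ be the set of these $\la$.

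The modules $\cB(\la)$ have bounded length. By Proposition \ref{P four}(i) and the definition of a family, there is a number $N$ with the following property. For each $\mu\in D$, the equality
\begin{equation}\label{E full}
\gen{u_\mu}(\cB(\la))=F(\cB(\la))
\end{equation}
fails for at most $N$ values $\la\in D$. Passing to the ultraproduct over $\la$, we obtain
\begin{equation}\label{E H}
\gen{u_\mu}(H)=F(H)\qquad\text{for all }\mu\in D .
\end{equation}

Among any $N+1$ elements of $D$ there is one, say $\la$, such that \eqref{E full} holds for most $\mu$. For these $\mu$, choose maps $Y\oplus\cB(\mu)\to\cB(\la)$ which send $u_\mu$ to $w_\la$. Take their ultraproduct, restrict it to $X$, and compose with a retraction of the ultrapower $\cB(\la)\otimes k^*$ onto $\cB(\la)$. We obtain a map $X\to\cB(\la)$ which sends $u$ to $w_\la$. By \eqref{E H}, there is also a map $Y\oplus\cB(\la)\to H$ which sends $u_\la$ to $w$. Together they give
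\[
w=\theta v+\eta w,
\]
where $\theta:Y\to H$, and $\eta\in\End_A(H)$ factors through $\cB(\la)$. The indecomposable summands of $H$ have infinite length, so $\eta$ lies in the radical of $\End_A(H)$. Thus $w=(1-\eta)^{-1}\theta v$.
\end{proof}

By a \emph{list} we mean a set of isomorphism classes of indecomposable modules which consists of members of finitely many families, together with modules of finite length, finitely many of each length.

\begin{prop}\label{P list}
Let $M$ be an endofinite module. There are a list and a coherent functor $\Phi$ with $\Phi(M)=0$, such that every endofinite module $L$ with $\Phi(L)=0$ is a direct sum of modules from the list.
\end{prop}

\begin{proof}
We use induction on $\ell$, the case $J=0$ being clear. We construct successive stages with the following property.
\begin{itemize}
\item[$(*)_i$] There are a list and a coherent functor $\Phi_i$ with $\Phi_i(M)=0$, such that $r_iL$ is a direct sum of modules from the list whenever $L$ is endofinite and $\Phi_i(L)=0$.
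\end{itemize}
Note that $r_iL$ is endofinite, because it is stable under $\End_A(L)$. The algebra $A/I$ is not wild, so the induction hypothesis for $r_0M$ gives $(*)_0$.

Assume $(*)_i$ and $X=r_iM\ne M$. The connecting map $\partial:\Hom_A(S,M/X)\to F(X)$ is admissible by Lemma \ref{L adm}. Let $W$ be the direct sum of representatives of the finitely many indecomposable summands of $X$ of finite length. For $u\ne0$, the element $\partial u$ is supported on finitely many summands of $X$. By Lemma \ref{L generic}, we have $\gen{\partial u}=\gen v$ for some $v\in F(Y)$, where $Y$ is a summand of a finite power of $W$. In particular $Y\in\cC_i$, and $v$ is admissible.

Choose $u\ne0$ such that $\dim\gen{\partial u}(W)$ is minimal, and put $P_i=\gen{\partial u}$. This defines the next stage, and $r_{i+1}M\ne r_iM$. We use the notation of \S4 for $P=P_i$. Let $\Phi_{i+1}(L)$ be the direct sum of $\Phi_i(L)$ and the kernels of the following maps on $U_i(L)$:
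\[
\gamma_h\partial\quad(1\le h\le n),\qquad\text{and, in the pencil case,}\quad(\gamma'-\la\gamma_1)\partial\quad(\la\in\Sigma).
\]

By minimality, every nonzero $u'\in U_i(M)$ satisfies $\gen{\partial u'}(W)=P(W)$, so $\partial u'$ generates $P$. Its top then generates $P/P'$. This means that every $\gamma_h\partial u'$ is nonzero and that, in the pencil case,
\begin{equation}\label{E indep}
\gamma_1\partial u'\text{ and }\gamma'\partial u'\text{ are linearly independent.}
\end{equation}
Hence $\Phi_{i+1}(M)=0$.

Let $L$ be endofinite with $\Phi_{i+1}(L)=0$. The spaces $U_i(L)$ and $m_{W_1}(r_iL)$ have finite length over $\End_A(L)$. So Proposition \ref{P normal} applies to $U_i(L)\to P(r_iL)$, and $r_{i+1}L$ is a direct sum of standard modules and a summand of $r_iL$. By Lemma \ref{L standard}, we may add the standard modules to the list. This proves $(*)_{i+1}$.

The $r_iM$ are strictly increasing $\End_A(M)$-submodules, so $r_iM=M$ for some $i$. We then put $\Phi(L)=\Phi_i(L)\oplus L/r_iL$.
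\end{proof}

\begin{thm}\label{T families}
If $A$ is not wild, then (1) of Theorem \ref{Main} holds.
\end{thm}

\begin{proof}
Proposition \ref{P list}, with $L=M$, shows that every generic module is the generic member of a family. This gives the last assertion of (1).

Let $\mathcal S$ be a set of representatives of the indecomposable modules of endolength at most $d$. Take any ultrafilter on $\mathcal S$. The corresponding ultraproduct $M$ is endofinite by Proposition \ref{P endo}(ii). The functor $\Phi$ of Proposition \ref{P list} vanishes on $M$, hence on most elements of $\mathcal S$. Thus every ultrafilter on $\mathcal S$ contains a subset of a list.

It follows that finitely many lists cover $\mathcal S$, since otherwise the complements of all lists would lie in a common ultrafilter. Apart from members of its families, a list has only finitely many modules of endolength at most $d$.
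\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Tree decompositions}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove (2) of Theorem \ref{Main}. The number of layers of a module is not bounded, so we have to attach each layer without enlarging the bags already constructed.

\begin{lem}\label{L tree}
Let $(M_\sigma)$ be a tree decomposition of $M$ of width at most $w$.
\begin{enumerate}
\item Choose a root. Let $N_\sigma$ be submodules such that $N_\sigma$ is contained in $M'_\sigma=M_\sigma+\sum_\tau N_\tau$, where $\tau$ runs over the children of $\sigma$. Then $(M'_\sigma)$ is a tree decomposition.
\item If $R\subset M$ has length at most $m$, then $M$ has a tree decomposition of width at most $w+2m\ell$ in which one bag contains $R$.
\item Let $\partial:K^m\to F(M)$ be given by $m$ cocycles, each having its image in a bag. Then we obtain a tree decomposition of $M[\partial]$ by adding $m$ leaves whose bags have length at most $\ell$.
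\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\tau$ be a child of $\sigma$. Let $M^-$ and $M^+$ be the sums of the old bags on the sides of $\tau$ and $\sigma$. By induction from the leaves, $N_\tau\subset M^-$, and the sums of the new bags are $M^-$ and $M^++N_\tau$. Their intersection is $(M_\sigma\cap M_\tau)+N_\tau$, which lies in $M'_\sigma\cap M'_\tau$.

(ii) The branches at a node $\sigma$ are independent modulo $M_\sigma$. So we may replace a node by a path of nodes with the same bag, and assume that each node has at most two children. Write each of $m$ generators of $R$ as a sum of elements of the bags. Let $N_\sigma$ be generated by the $m$ partial sums over $\sigma$ and its descendants, and apply (i). The new bag at the root contains $R$.

(iii) We have $M[\partial]=M+\sum_jAz_j$. Here $Az_j\cap M$ is the image of the $j$-th cocycle, and the $Az_j$ are independent modulo $M$. Attach the leaf $Az_j$ to a bag containing $Az_j\cap M$. The two sides of the new edge meet in $Az_j\cap M$, and the intersections across the old edges do not change.
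\end{proof}

\begin{thm}\label{T width}
If $A$ is not wild, then every module $M$ of finite length has a tree decomposition of width at most $12\ell^3$.
\end{thm}

\begin{proof}
A direct sum is decomposed by joining the trees of its summands. This settles the case $J=0$, and we proceed by induction on $\ell\ge2$.

Take the stages constructed for $M$ in the proof of Proposition \ref{P list}, with $r_NM=M$. By \eqref{E indep}, the Kronecker representations which occur for $M$ are preprojective. So each indecomposable summand of $r_{j+1}M$ is isomorphic to a summand of $r_jM$, to a star, or to a string.

Let $W$ be an indecomposable summand of $r_jM$. For $j\le l<N$ we have $W\in\cC_l$. Propositions \ref{P four}(ii) and \ref{P pencil} give
\begin{equation}\label{E six}
\dim F(W)/P_l'(W)\le4+2=6 .
\end{equation}
A \emph{port} of $W$ is a sequence of six cocycles $\Omega\to W$ whose classes span $F(W)/P'_l(W)$ for all these $l$. If a set of cocycles spans each of these finitely many quotients, then six suitable $k$-linear combinations of them form a port. This follows from \eqref{E six}, because $K$ is infinite.

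We prove the following by induction on $j$. The case $j=N$ gives the theorem.
\begin{quote}
\it Every indecomposable summand of $r_jM$ has a port and a tree decomposition of width at most $12\ell^3$ in which one bag contains the images of the six cocycles.
\end{quote}

For $j=0$, the summand is an $A/I$-module, so it has a tree decomposition of width at most $12(\ell-1)^3$. Choose any port. Its images generate a submodule of length at most $6\ell$. By Lemma \ref{L tree}(ii), we obtain width at most $12(\ell-1)^3+12\ell^2\le12\ell^3$.

We pass from $j$ to $j+1$. A summand of $r_jM$ keeps its port and its decomposition. So let $L=X_\Lambda[\partial_\Lambda]$ be a star or a string. The port of $W_h$ spans $F(W_h)/P_j'(W_h)$. By Proposition \ref{P normal}(ii), we may therefore replace the elements $y_h$ and $y'$ in $\partial_\Lambda$ by combinations of port cocycles with the same tops.

List the summands of $X_\Lambda$ as $Z_1,\dots,Z_q$. For a star the order is $W_1,\dots,W_n$. For a string it is
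\[
W_1\otimes1,\dots,W_n\otimes1,\ W_1\otimes x,\ \dots,\ W_n\otimes x^{m-1},\ W_1\otimes x^m .
\]
The basis elements $1,x,\dots,x^{m-1}$ of $\ol\Lambda$, or the element $1$ for a star, give cocycles which define $L$. Each is supported on an interval of $\{1,\dots,q\}$, and no two of these intervals contain the same pair $\{p,p+1\}$.

Every cocycle $\Omega\to L$ has its image in $r_0L\subset X_\Lambda$. Hence the ports of $Z_1,\dots,Z_q$ together span $F(L)/P'_l(L)$ for all $l>j$. Choose a port of $L$ among their linear combinations, and assign the whole interval $\{1,\dots,q\}$ to its six cocycles.

Let $R_p\subset Z_p$ be the sum of the images of the port of $Z_p$. It has length at most $6\ell$. The cocycles which define $L$, and those of the port of $L$, all take values in $\bigoplus_pR_p$. Form a path with bags $R_1,\dots,R_q$, and join its $p$-th node to a bag of $Z_p$ containing $R_p$. This is a tree decomposition of $X_\Lambda$. Take the $q$-th node as the root.

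For one of our cocycles $c$, let $c_{\le p}$ be its projection to $R_1\oplus\dots\oplus R_p$. Let $N_p$ be the sum of the images of $c_{\le p}$ over those $c$ whose interval contains $p$ and $p+1$. There are at most seven of them, so $N_p$ has length at most $7\ell$. Moreover $N_p\subset R_p+N_{p-1}$, where $N_0=0$. Apply Lemma \ref{L tree}(i), with $N_\sigma=0$ off the path. The bags off the path do not change, and those on the path have length at most $13\ell\le12\ell^3$.

The image of each of our cocycles now lies in the bag at the right end of its interval. In particular, the bag at the root contains the images of the port of $L$. Lemma \ref{L tree}(iii) gives the required tree decomposition of $L$.
\end{proof}

Lemma \ref{L wild}, Theorem \ref{T families} and Theorem \ref{T width} together prove Theorem \ref{Main}.

\end{document}
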